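\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ds}{(-\Delta)^s}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Uniqueness of steady waves]{Uniqueness of Stokes waves, of solitary water waves and of periodic solutions to fractional semilinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Stokes wave is uniquely determined by its flux and by the speeds of the fluid at the crest and at the trough. A solitary water wave is uniquely determined by its flux and its crest speed. There is no restriction on the amplitude. The results cover waves without stagnation points for every vorticity function in finite depth, and irrotational waves in finite or infinite depth, including the waves of greatest height. We also prove that Nekrasov's equation has exactly one positive solution for every $\mu>3$, and that this solution is nondegenerate. Thus the regular deep water Stokes waves of a given wavelength form a single analytic curve. The method starts from a nodal domain argument of Fall and Weth for the fractional Laplacian. It also shows, for every $s\in(0,1)$ and every locally Lipschitz function $f$, that an even periodic solution of $\Ds u=f(u)+\mathrm{const}$ which decreases on a half period is determined by its maximum and its minimum.
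\end{abstract}

\maketitle

\section{Introduction}

Let $g>0$, $m\in(0,\infty]$ and $\gamma\in C^1([0,m])$, where $\gamma\equiv0$ if $m=\infty$. We study uniqueness for the steady water wave problem
\begin{equation}\label{ww}
\left\{\begin{aligned}
&\Delta\psi+\gamma(\psi)=0&&\text{in }\Omega=\{(x,y)\in\R^2:\ \eta(x)<y<d\},\\
&\psi=0,\quad|\nabla\psi|^2=2gy&&\text{on }y=\eta(x),\\
&\psi=m&&\text{on }y=d,
\end{aligned}\right.
\end{equation}
and, for $s\in(0,1)$ and $\lambda\in\R$, for the fractional semilinear equation
\begin{equation}\label{frac}
\Ds u=f(u)+\lambda\qquad\text{in }\R.
\end{equation}
In \eqref{ww}, $\psi$ is the stream function in the frame of the wave, $m$ is the flux and $\gamma$ is the vorticity function. The coordinate $y$ is measured \emph{downwards} from the level at which Bernoulli's law gives speed zero. Hence the position $d$ of the bed plays the role of the Bernoulli constant, and it is not prescribed. The case $m=\infty$ is that of deep water. Then $d=\infty$, and the last condition is replaced by the requirement that $\nabla\psi\to(0,c)$ uniformly as $y\to\infty$, for some $c>0$.

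We consider solutions which are even in $x$. A solution is \emph{regular} if $\eta\in C^2(\R)$, $\psi\in C^2(\overline\Omega)$ and $\psi_y>0$ in $\overline\Omega$. It is a \emph{Stokes wave} if it is $2L$-periodic for some $L>0$ and $\eta$ is strictly increasing on $[0,L]$. It is a \emph{solitary wave} if $m<\infty$, $\eta$ is strictly increasing on $[0,\infty)$, and the surface, $\psi$ and $\nabla\psi$ converge uniformly as $|x|\to\infty$ to those of a regular parallel flow $\Psi(y)$ with
\begin{equation}\label{supercrit}
g\int\Psi_y^{-2}\,dy\le1,
\end{equation}
the integral being taken over the depth of the flow. For smooth solitary waves without stagnation, symmetry, monotonicity and \eqref{supercrit} are automatic \cite{KLW}. The speeds of the fluid at the crest and, for a Stokes wave, at the trough are
$$
q_c=\sqrt{2g\eta(0)}\qquad\text{and}\qquad q_t=\sqrt{2g\eta(L)}.
$$
If $\gamma\equiv0$, we also admit \emph{extreme} waves, or waves of greatest height. For these, $q_c=0$, $\psi\in C^1(\overline\Omega)$, the conditions for regularity hold away from the crests, and $\eta'(x)\to1/\sqrt3$ as $x\searrow0$. The last property is the corner of $120^\circ$ predicted by Stokes. It is no restriction, by \cite{AFT,Pl1,VW}. From now on, every wave is assumed to be regular or extreme.

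The existence theory for \eqref{ww} is classical. Up to scaling, regular deep water Stokes waves correspond one-to-one to the pairs $(\mu,\theta)$ which solve Nekrasov's equation
\begin{equation}\label{nek}
(-\Delta)^{1/2}\theta=\frac13\,\frac{\sin\theta}{\mu^{-1}+\int_0^\phi\sin\theta},\qquad 0<\theta<\frac\pi2\ \text{ in }(0,\pi),
\end{equation}
see \cite{To2}. Here $\mu=3gcL/(\pi q_c^3)$, and the smooth, odd, $2\pi$-periodic function $\theta(\phi)$ is the inclination of the surface. Keady and Norbury \cite{KN} proved that \eqref{nek} has a solution for every $\mu>3$, and Toland \cite{To1} obtained an extreme wave by letting $\mu\to\infty$. Amick and Toland \cite{AT1} constructed a connected set of irrotational solitary waves on which $gm/q_c^3$ takes every value in $(1,\infty)$, and an extreme solitary wave in the limit. For large periodic waves with vorticity, see \cite{CoSt}.

Much less is known about whether these are all the waves. An early variational approach to symmetry and uniqueness was proposed by Garabedian \cite{Ga}. Uniqueness theorems are available near parallel flows, for instance for near-critical Bernoulli constants \cite{KKL}. With computer assistance, Kobayashi proved uniqueness for \eqref{nek} in a bounded range of $\mu$ \cite{Ko1} and for the extreme wave in deep water \cite{Ko2}. We know of no result which covers all amplitudes. The choice of data matters, since Plotnikov \cite{Pl2} showed that the Froude number does not determine a solitary wave.

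Equation \eqref{frac} contains the standard nonlocal models for such waves. Amick and Toland \cite{AT2} proved uniqueness for the Benjamin--Ono equation. For power nonlinearities, Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS} treated decaying solutions of Morse index one. Fall and Weth \cite{FW} removed the assumption on the Morse index for the quadratic equation on the line, and a larger class of nonlinearities is covered in \cite{JZZ}. An approach through a bound on the Morse index is not available for \eqref{ww}, because the index is unbounded as the extreme wave is approached \cite{Pl2,BDT}.

Our main result is the following.

\begin{theorem}\label{th:main}
Let $g$, $m$ and $\gamma$ be fixed.
\begin{itemize}
\item[(i)] Two Stokes waves with the same crest speed $q_c$ and the same trough speed $q_t$ coincide.
\item[(ii)] Two solitary waves with the same crest speed $q_c$ coincide.
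\end{itemize}
\end{theorem}

The wavelengths, the Bernoulli constants and the wave speeds are not assumed to be equal. Their equality is part of the conclusion. In the irrotational case we obtain a complete list of solitary waves.

\begin{corollary}\label{cor:sol}
Let $\gamma\equiv0$ and $m<\infty$. A solitary wave with crest speed $q_c$ exists if and only if $0\le q_c<(gm)^{1/3}$, and it is unique. In particular, every regular solitary wave belongs to the connected set of \cite{AT1}, and there is exactly one solitary wave of greatest height.
\end{corollary}

Our second main result settles uniqueness and nondegeneracy for Nekrasov's equation.

\begin{theorem}\label{th:nek}
Equation \eqref{nek} has no solution for $0<\mu\le3$ and exactly one solution $\theta_\mu$ for every $\mu>3$. The linearization of \eqref{nek} at $\theta_\mu$, with $\mu$ fixed, has no nontrivial odd $2\pi$-periodic solution. The map $\mu\mapsto\theta_\mu$ is real analytic, and $q_c/q_t$ decreases strictly from $1$ to $0$ along this curve. For every $L>0$ and $r\in[0,1)$, there is exactly one deep water Stokes wave with wavelength $2L$ and $q_c/q_t=r$.
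\end{theorem}

Thus the set of deep water Stokes waves has no secondary bifurcation points and no detached components. Every property known along the primary branch, such as the slope bound of \cite{Am}, holds for all of them. The case $r=0$ gives a proof of the result of \cite{Ko2} which needs no computer. Together with the existence of a convex extreme wave \cite{PT}, it shows that the extreme wave is convex between its crests.

Finally, we return to \eqref{frac}. In \cite[Remark 1.4]{FW}, Fall and Weth raise the question of uniqueness for even periodic solutions which decrease on a half period. The period is not a suitable datum in general, as the branch of such solutions may have a fold \cite{NLP}. We show that the two extreme values are suitable data, whatever the nonlinearity.

\begin{theorem}\label{th:frac}
Let $s\in(0,1)$, and let $f:\R\to\R$ be locally Lipschitz. For $j=1,2$, let $u_j$ be a bounded even solution of \eqref{frac} with $\lambda=\lambda_j$, and suppose that $u_1(0)=u_2(0)$. Then $u_1\equiv u_2$ in each of the following cases.
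\begin{itemize}
\item[(i)] Each $u_j$ is $2L_j$-periodic and strictly decreasing on $[0,L_j]$, and $u_1(L_1)=u_2(L_2)$.
\item[(ii)] Each $u_j$ is strictly decreasing on $[0,\infty)$, and $\lambda_1=\lambda_2$.
\end{itemize}
\end{theorem}

For smooth convex $f$ and decaying solutions, (ii) also follows from the linear uniqueness theorem of \cite{FLS}.

Let us describe the proofs. In \cite[Section 5]{FW}, Fall and Weth study the extension of an even solution of a linearized equation. They use the positivity of the linearized operator on odd functions to show that every nodal domain of this extension crosses the axis of symmetry. We transfer this idea to the difference $w$ of two solutions of the nonlinear problem, and we replace positivity by the sliding method of Berestycki and Nirenberg \cite{BN}. If the two crests have the same height, it follows that no nodal domain of $w$ can surround the crest. This forces $w$ to have a sign on the vertical line below the crest. For periodic waves we apply this twice, once with the crests aligned and once with the troughs aligned. The first comparison supplies the boundary information needed for the second. The nondegeneracy in Theorem \ref{th:nek} has a separate proof. It rests on a weighted quadratic identity, in the spirit of the Hamiltonian identities of \cite{CS,FLS}.

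\begin{remark}
We do not determine which pairs $(q_c,q_t)$ occur in finite depth. Nor do we prove that a wave is determined by its depth, its wavelength and its height.
\end{remark}

In Section \ref{s:prelim} we put \eqref{ww} and \eqref{frac} into a common framework. Section \ref{s:nodal} contains the analysis of nodal domains. In Section \ref{s:uniq} we deduce Theorems \ref{th:main} and \ref{th:frac} and Corollary \ref{cor:sol}. Theorem \ref{th:nek} is proved in Section \ref{s:nek}. The appendix, which is needed only for extreme waves, describes the difference of two such waves near the crest.

\section{Preliminaries}\label{s:prelim}

Let $S=\R\times[0,m)$, with coordinates $(x,p)$, and let $S^\circ=\R\times(0,m)$. We call $\{p=0\}$ the \emph{top}. A \emph{profile} with half period $L\in(0,\infty]$ is a function $H\in C(S)\cap C^2(S^\circ)$ with the following properties. It is even in $x$, it is $2L$-periodic if $L<\infty$, and it is nondecreasing in $x\in[0,L)$, strictly so on the top.

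Fix two profiles $H_1,H_2$. A \emph{difference} is a function $w=K_1-K_2$, where $K_1,K_2$ are horizontal translates of $H_1,H_2$, taken in either order. We use the following terms.
\begin{itemize}
\item A \emph{cell} for $w$ is a set $Q=[x_0,x_1]\times[0,m)$, with $x_0<x_1$ finite, on which $K_1$ and $K_2$ are nondecreasing in $x$. Its \emph{sides} are the sets $\{x_i\}\times[0,m)$.
\item A side is \emph{pinned} if $K_1$ and $K_2$ are even with respect to it and $w$ vanishes at its top point.
\item A \emph{nodal domain} is a connected component of $\{w\ne0\}\cap Q$.
\end{itemize}

\begin{definition}
The pair $H_1,H_2$ is \emph{admissible} if every difference $w$ has the following properties.
\begin{itemize}
\item[(A1)] $\dv(A\nabla w)=0$ in $S^\circ$ for a symmetric, positive definite matrix field $A\in C^1(S^\circ)$.
\item[(A2)] As $p\to m$, $w$ tends uniformly in $x$ to a constant $w_\infty\in[-\infty,\infty]$, which does not depend on the translations.
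\item[(A3)] If $w$ vanishes at a point of the top and does not change sign near this point, then $w\equiv0$.
\item[(A4)] Let $\Sigma$ be a pinned side of a cell $Q$, and let $E\subset Q$ be a compact set which is disjoint from the opposite side. Then only finitely many nodal domains contained in $E$ meet $\Sigma$.
\end{itemize}
\end{definition}

The equation in (A1) has the unique continuation property: a weak solution which vanishes on an open set vanishes identically \cite{AKS}. By the strong maximum principle, it follows that
\begin{equation}\label{noextr}
\text{a nonconstant difference has no local extremum in $S^\circ$.}
\end{equation}

\subsection{Water waves}
Since $\psi_y>0$ away from the crests, we can describe a wave by its Dubreil-Jacotin function $H$. It is defined by $\psi(x,H(x,p))=p$, so that $H(x,0)=\eta(x)$. Put $W(v)=(1+v_1^2)/(2v_2)$ for $v\in\R\times(0,\infty)$. Since $\psi_x=-H_x/H_p$ and $\psi_y=1/H_p$, problem \eqref{ww} gives
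\begin{equation}\label{height}
\dv\bigl(\nabla W(\nabla H)\bigr)=\gamma(p)\quad\text{in }S^\circ,\qquad-\partial_2W(\nabla H)=gH\quad\text{on the top}.
\end{equation}
The Hessian of $W$ is positive definite, because $\partial_1^2W=v_2^{-1}$ and $\det D^2W=v_2^{-4}$.

\begin{lemma}\label{lem:wwadm}
The functions $H_1,H_2$ of two Stokes waves, or of two solitary waves, with the same $g,m,\gamma$ form an admissible pair of profiles.
\end{lemma}

\begin{proof}
For a regular wave, $H_x$ is a weak solution of $\dv(D^2W(\nabla H)\nabla H_x)=0$. On the boundary of $(0,L)\times(0,m)$ it is nonnegative on the top and vanishes elsewhere, including at infinity. Hence $H_x\ge0$ in this set. For an extreme wave, the same argument applies to the harmonic function $-\psi_x$. So $H_1$ and $H_2$ are profiles.

By \eqref{height}, (A1) holds with $A=\int_0^1D^2W(\nabla K_2+t\nabla w)\,dt$, and
\begin{equation}\label{robin}
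-(A\nabla w)_2=gw\qquad\text{on the top, away from stagnation points.}
\end{equation}
If $m<\infty$, then $H_j\to d_j$ uniformly as $p\to m$. If $m=\infty$, the Fourier expansion of $\psi_j$ gives $H_j=p/c_j+\mathrm{const}+o(1)$ uniformly as $p\to\infty$. This proves (A2).

Suppose that $w$ vanishes at a point of the top. Since stagnation points are the zeros of $K_j$, this point is a stagnation point for both waves or for neither. In the first case, (A3) follows from Proposition \ref{prop:corner}. In the second case, if $w$ does not change sign nearby, then $w_x=0$ at this point, and \eqref{robin} gives $w_p=0$. By Hopf's lemma and the strong maximum principle, $w$ vanishes near the point. Hence $w\equiv0$.

For (A4) we may assume that $w\not\equiv0$. The only possible stagnation point in $E$ is the top point of $\Sigma$. If it is a stagnation point, then $\gamma\equiv0$. So $w|_\Sigma$ is real analytic for $0<p<m$, and by Proposition \ref{prop:corner} it has no zeros for small $p>0$. Thus $w|_\Sigma$ has finitely many zeros in each compact set, which gives (A4).

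Otherwise, let $D\subset E$ be a nodal domain, and test the equation with $\varphi=w1_D$. On $\Sigma$ we have $(A\nabla w)_1=\partial_1W(\nabla K_1)-\partial_1W(\nabla K_2)=0$. Put $D_0=\{x:(x,0)\in D\}$. For a fixed $r>2$, the trace and Poincar\'e inequalities and \eqref{robin} give
\begin{equation}\label{energy}
\|\varphi(\cdot,0)\|_{L^r}^2\le C\int_DA\nabla w\cdot\nabla w\le C\int_{D_0}w^2\,dx\le C|D_0|^{1-2/r}\|\varphi(\cdot,0)\|_{L^r}^2,
\end{equation}
with $C$ independent of $D$. The integral over $D$ is positive, so $|D_0|$ is bounded below by a positive constant. The sets $D_0$ are disjoint, and (A4) follows.
\end{proof}

For irrotational waves we also use conformal variables. Let $\phi$ be the harmonic conjugate of $\psi$ which vanishes at $x=0$ and for which $\xi=\psi+i\phi$ is a holomorphic function of $Z=y+ix$. Since $\phi$ increases strictly along each streamline, we may regard $Z$ as a function of $\xi=p+i\phi$, where $0\le p<m$. We write
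$$
Z'(\xi)=e^{-\zeta(\xi)},\qquad\zeta=\log q+i\theta,\qquad|\theta|<\frac\pi2.
$$
Then $q=|\nabla\psi|$, $\tan\theta=H_x$ and $\zeta(\bar\xi)=\overline{\zeta(\xi)}$. On the surface $p=0$, a prime on a real function denotes $\partial_\phi$. There we have $q^2=2gy$ and $y'=q^{-1}\sin\theta$, and therefore
\begin{equation}\label{LC}
q(\phi)^3=q_c^3+3g\int_0^\phi\sin\theta,\qquad-\partial_p\theta=(\log q)'=gq^{-3}\sin\theta.
\end{equation}

\subsection{The fractional equation}
Let $u_1,u_2$ be as in Theorem \ref{th:frac}. Iterating \cite[Propositions 2.8 and 2.9]{Si}, we find that $u_j\in C^{1,\alpha}(\R)$ for some $\alpha>\max\{0,2s-1\}$. Let $V_j(x,p)$ be the Caffarelli--Silvestre extension of $u_j$, given by the Poisson integral \cite{CaSi}. It solves $\dv(p^{1-2s}\nabla V_j)=0$ and has locally finite weighted energy. For a constant $d_s>0$, the function $-d_sp^{1-2s}\partial_pV_j$ extends continuously to the top, with boundary value $\Ds u_j$.

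\begin{lemma}\label{lem:fracadm}
The functions $H_j=-V_j-\lambda_jp^{2s}/(2sd_s)$ form an admissible pair of profiles with $m=\infty$.
\end{lemma}

\begin{proof}
The maximum principle applied to $\partial_xV_j$ shows that $H_j$ is a profile. Property (A1) holds with $A=p^{1-2s}I$. As $p\to\infty$, $V_j$ tends uniformly to the mean value of $u_j$ in case (i), and to $u_j(\infty)$ in case (ii). This gives (A2). On the top we have $d_sp^{1-2s}\partial_pH_j=f(u_j)$, so every difference satisfies $|p^{1-2s}\partial_pw|\le C|w|$ there.

If $w\not\equiv0$ vanishes at a point of the top and is nonnegative nearby, then $p^{1-2s}\partial_pw>0$ at this point, by \eqref{noextr} and the Hopf lemma \cite[Proposition 4.11]{CS}. This is impossible, so (A3) holds. Finally, traces of functions of finite weighted energy lie locally in $H^s$, and hence in $L^r$ for some $r>2$. So \eqref{energy} remains valid and gives (A4).
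\end{proof}

\section{Nodal domains of differences}\label{s:nodal}

Throughout this section, $w=K_1-K_2$ is a difference of an admissible pair, and $Q=[0,l]\times[0,m)$ is a cell for $w$. We call a nodal domain $D$ \emph{decaying} if $w1_D\to0$ uniformly as $p\to m$. In this case $|w|$ attains its maximum over $D$. Nodal domains which are relatively compact in $Q$ are decaying. If $w_\infty\ge0$, then all negative nodal domains are decaying.

\begin{lemma}\label{lem:slide}
Every decaying nodal domain meets a side of $Q$.
\end{lemma}

\begin{proof}
Suppose that $D$ is decaying and meets neither side. Exchanging $K_1$ and $K_2$ if necessary, we may assume that $w>0$ in $D$. For $0<h<l$, let $Q_h=[0,l-h]\times[0,m)$ and
$$
w_h(x,p)=K_1(x,p)-K_2(x+h,p),\qquad D_h=D\cap Q_h\cap\{w_h>0\}.
$$
By monotonicity,
\begin{equation}\label{segment}
w(x',p)\ge w_h(x,p)\qquad\text{if }0\le x\le x'\le x+h\le l,
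\end{equation}
and the inequality is strict for $p=0$. It follows that $D_h$ is a union of components of $Q_h\cap\{w_h>0\}$, and that $[x,x+h]\times\{p\}\subset D$ for every $(x,p)\in D_h$. In particular, $D_h$ does not meet the sides of $Q_h$. If $D_h$ is not empty, then $w_h$ is nonconstant. Moreover, it attains its maximum over $D_h$, because $w_h\le w$ and $D$ is decaying. By \eqref{noextr}, $D_h$ then meets the top.

Let $h_*$ be the supremum of all $h$ with $D_h\ne\varnothing$. Clearly $h_*>0$. Taking a limit of points of $D_h$ on the top, we find $(x_*,0)\in\overline D$ with $x_*+h_*\le l$ and $w_{h_*}(x_*,0)\ge0$. By the strict form of \eqref{segment}, $w$ is positive on $[x_*,x_*+h_*]\times\{0\}$. This segment therefore lies in $D$, so that $0<x_*<x_*+h_*<l$.

The maximality of $h_*$ now implies that $w_{h_*}\le0$ near $(x_*,0)$. By (A3), $w_{h_*}\equiv0$. But then \eqref{segment} shows that $w>0$ on $[0,x_*]\times\{0\}$. Hence $D$ meets the left side, which is a contradiction.
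\end{proof}

The next lemma is the main step. It states that no nodal domain surrounds the top point of a pinned side.

\begin{lemma}\label{lem:ring}
If $\Sigma$ is a pinned side of $Q$, then no nodal domain meets both $\Sigma$ and the top.
\end{lemma}

\begin{proof}
Let $O$ be the top point of $\Sigma$, and suppose that a nodal domain $D_1$ meets both $\Sigma$ and the top. Then $w\not\equiv0$. By (A3) and the evenness of $w$, every neighbourhood of $O$ in $Q$ contains points with $w>0$ and points with $w<0$.

The set $D_1$ is connected and relatively open in $Q$, and $O\notin D_1$. So $D_1$ contains a simple polygonal arc $\Gamma_1$ from $\Sigma$ to the top whose endpoints are not corners and whose other points lie in the interior of $Q$. By the Jordan curve theorem, $\Gamma_1$ cuts off a relatively open neighbourhood $E_1$ of $O$ in $Q$, with relative boundary $\Gamma_1$. The closure of $E_1$ is a compact subset of $Q$ which is disjoint from the opposite side.

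Choose a point of $E_1$ at which $w$ has the sign opposite to its sign on $D_1$, and let $D_2$ be the nodal domain of this point. Since $D_2$ cannot meet $\Gamma_1$, we have $D_2\subset E_1$. By Lemma \ref{lem:slide}, $D_2$ meets $\Sigma$. Since $w$ is even with respect to $\Sigma$, a maximum point of $|w|$ in $D_2$ is a local extremum point of $w$ in $S$. By \eqref{noextr}, it lies on the top.

Thus $D_2$ also meets both $\Sigma$ and the top, and we may repeat the construction. We obtain nodal domains $D_j$, arcs $\Gamma_j\subset D_j$ and sets $E_1\supset E_2\supset\cdots$ with $D_{j+1}\subset E_j$. For $k>j$ we have $D_k\subset E_j$, whereas $D_j\not\subset E_j$. So the $D_j$ are pairwise distinct, which contradicts (A4).
\end{proof}

\begin{proposition}\label{prop:sign}
Let $\Sigma$ be a pinned side of $Q$, and let $\Sigma'$ be the opposite side, with outer normal $\nu$. Suppose that $w_\infty\ge0$.
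\begin{itemize}
\item[(i)] If $\partial_\nu w\ge0$ on $\Sigma'\cap S^\circ$, then $w\ge0$ on $\Sigma$.
\item[(ii)] If $w\ge0$ on $\Sigma'$, then $w\equiv0$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $w\not\equiv0$, so that $w$ is nonconstant. Let $D$ be a negative nodal domain. It is decaying, so $w$ attains its minimum over $D$. By \eqref{noextr} and evenness, a minimum point lies on the top or on $\Sigma'\cap S^\circ$. The second possibility is excluded by Hopf's lemma in case (i), and by the sign of $w$ in case (ii). Hence $D$ meets the top, and by Lemma \ref{lem:ring} it does not meet $\Sigma$. This proves (i).

In case (ii), $D$ meets neither side, contrary to Lemma \ref{lem:slide}. So $w\ge0$ in $Q$, and (A3) at the top point of $\Sigma$ gives $w\equiv0$.
\end{proof}

\section{Uniqueness}\label{s:uniq}

\subsection{The periodic case}

\begin{proof}[Proof of Theorems \ref{th:main}(i) and \ref{th:frac}(i)]
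By Lemmas \ref{lem:wwadm} and \ref{lem:fracadm}, we have an admissible pair with
$$
H_1(0,0)=H_2(0,0)\qquad\text{and}\qquad H_1(L_1,0)=H_2(L_2,0).
$$
We may assume that $h=L_1-L_2\ge0$. Then $Q=[0,L_2]\times[0,m)$ is a cell for both of the differences
$$
w^c(x,p)=H_1(x,p)-H_2(x,p),\qquad w^t(x,p)=H_1(x+h,p)-H_2(x,p).
$$
The left side $\Sigma^c$ is pinned for $w^c$, and the right side $\Sigma^t$ is pinned for $w^t$. By monotonicity and symmetry,
$$
w^c\le w^t\ \text{ in }Q,\qquad\partial_xw^c\ge0\ \text{ on }\Sigma^t\cap S^\circ,\qquad\partial_xw^t\ge0\ \text{ on }\Sigma^c\cap S^\circ.
$$
The two differences have the same limit $w_\infty$.

Suppose first that $w_\infty\ge0$. Proposition \ref{prop:sign}(i) gives $w^c\ge0$ on $\Sigma^c$. Hence $w^t\ge0$ on $\Sigma^c$, and Proposition \ref{prop:sign}(ii) gives $w^t\equiv0$.

If $w_\infty\le0$, we apply Proposition \ref{prop:sign}(i) to $-w^t$ and obtain $w^t\le0$ on $\Sigma^t$. Hence $-w^c\ge0$ on $\Sigma^t$, and Proposition \ref{prop:sign}(ii) gives $w^c\equiv0$.

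In both cases $H_2$ is a translate of $H_1$. The minimal periods therefore agree, so $h=0$ and $H_1\equiv H_2$.
\end{proof}

\subsection{The solitary case}

\begin{proof}[Proof of Theorems \ref{th:main}(ii) and \ref{th:frac}(ii)]
Let $w=H_1-H_2$. For every $l>0$, the set $[0,l]\times[0,m)$ is a cell with pinned side $\Sigma=\{0\}\times[0,m)$. We claim that, after exchanging the indices if necessary, one of the following holds:
\begin{itemize}
\item[(a)] $w_\infty>0$, and $w(l,\cdot)>0$ for large $l$;
\item[(b)] $w_\infty=0$, and $w\to0$ uniformly as $x\to\infty$.
\end{itemize}
For \eqref{frac} this is clear, since $w\to u_2(\infty)-u_1(\infty)$ as $|(x,p)|\to\infty$.

For \eqref{ww}, the limiting parallel flow is determined by its surface speed $c$. Its Dubreil-Jacotin function is
$$
H^c(p)=\frac{c^2}{2g}+\int_0^p\frac{dt}{v_c(t)},\qquad v_c(t)=\Bigl(c^2-2\int_0^t\gamma\Bigr)^{1/2},
$$
and so $\partial_cH^c(p)=c\,\bigl(g^{-1}-\int_0^pv_c^{-3}\bigr)$. Condition \eqref{supercrit} reads $g\int_0^mv_c^{-3}\le1$. If it holds for some $c$, then it holds strictly for all larger $c$. Hence $c_1>c_2$ implies that $H^{c_1}>H^{c_2}$ on $[0,m]$, which gives (a). If $c_1=c_2$, we have (b).

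In case (a), Proposition \ref{prop:sign}(ii) yields $w\equiv0$, a contradiction. In case (b), $|w|$ attains its maximum over every component of $\{w\ne0\}$ in $[0,\infty)\times[0,m)$. By \eqref{noextr}, every such component meets the top. None of them can meet $\Sigma$, by Lemma \ref{lem:ring} with $l$ large. Thus $w=w_x=0$ on $\Sigma\cap S^\circ$. It follows that $w1_{\{x>0\}}$ is a weak solution of the equation in (A1), and unique continuation gives $w\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sol}]
In view of Theorem \ref{th:main} and \cite{AT1}, it remains to recall why $q_c^3<gm$ for a regular wave. In the half strip $\{\phi>0,\ 0<p<m\}$, the harmonic function $\theta$ vanishes at $\phi=0$, at $p=m$ and at infinity. So its maximum $\theta_*>0$ is attained on the surface, and $\theta\le\theta_*(1-p/m)$. At a maximum point, \eqref{LC} gives $gq^{-3}\sin\theta_*\ge\theta_*/m$. Hence $q_c^3\le q^3<gm$.
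\end{proof}

\section{Nondegeneracy and uniqueness for Nekrasov's equation}\label{s:nek}

We scale a regular deep water Stokes wave so that $g=1$ and $cL=\pi$. Then $q_c^3=3/\mu$, the relations \eqref{LC} become \eqref{nek}, and
\begin{equation}\label{fourier}
\zeta(\xi)=\log c+\sum_{k\ge1}\zeta_ke^{-k\xi},\qquad\zeta_k\in\R.
\end{equation}
On odd $2\pi$-periodic functions, the inverse of $(-\Delta)^{1/2}$ is the integral operator $G$ on $(0,\pi)$ with the positive symmetric kernel
$$
G(\phi,t)=\frac1\pi\log\left|\frac{\tan(t/2)+\tan(\phi/2)}{\tan(t/2)-\tan(\phi/2)}\right|.
$$
We note that
\begin{equation}\label{kernel}
G(\phi,t)\ge\frac2\pi\tan\frac\phi2\,\cot\frac t2\ge\frac{\pi-t}\pi\tan\frac\phi2\qquad\text{for }0<\phi<t<\pi.
\end{equation}
On the surface, put $U=q\cos\theta$ and $T=\cot(\phi/2)$. The first two assertions of the next lemma are known properties of Stokes waves. We include their short proofs.

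\begin{lemma}\label{lem:apriori}
For every solution of \eqref{nek} we have $U'\ge0$ on $(0,\pi)$, $c\ge1$, and
\begin{equation}\label{lower}
T\sin\theta\ge\frac1q-1\qquad\text{on }(0,\pi).
\end{equation}
\end{lemma}

\begin{proof}
The pressure $P=y-q^2/2$ is superharmonic, vanishes on the surface and tends to $+\infty$ with the depth. So $0\le\partial_pP=q^{-1}\cos\theta-q^2\theta'$ on the surface. By \eqref{LC},
$$
U'=q\sin\theta\,(q^{-3}\cos\theta-\theta')\ge0.
$$

Let $J=\int_0^\pi\theta\sin\phi\,d\phi$ and $d\varrho=\sin\theta\sin\phi\,d\phi$. We compare the coefficients of $e^{-\xi}$ in $\zeta$ and in $e^{\pm\zeta}$, and we test \eqref{nek} with $\sin\phi$. This gives
\begin{equation}\label{moments}
\int_0^\pi q\,d\varrho=cJ,\qquad\int_0^\pi q^{-1}\,d\varrho=\frac Jc,\qquad\int_0^\pi q^{-3}\,d\varrho=J.
\end{equation}
By the Cauchy--Schwarz inequality, $c^{-2}\le c$. Hence $c\ge1$.

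Since $e^\zeta=U+iq\sin\theta$ on the surface, $U$ has mean value $c$ and $q\sin\theta=GU'$. Using \eqref{kernel} and $U'\ge0$, we get
$$
Tq\sin\theta\ge\frac1\pi\int_\phi^\pi(\pi-t)U'(t)\,dt=\frac1\pi\int_\phi^\pi\bigl(U(t)-U(\phi)\bigr)\,dt\ge c-U\ge1-q.\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:nondeg}
Let $\theta$ solve \eqref{nek}. Let $b\in C^1(\R)$ be an odd $2\pi$-periodic solution of the linearized equation
$$
(-\Delta)^{1/2}b=a',\qquad\text{where }a=q^{-3}Y\text{ and }Y(\phi)=\int_0^\phi b\cos\theta.
$$
Then $b\equiv0$.
\end{proposition}

\begin{proof}
By a bootstrap argument, $a$ and $b$ are smooth. The equation says that $a+ib$ is the boundary value of a holomorphic function $F$ of the variable $e^{-\xi}$ in the unit disc. Since $F$ vanishes at $\xi=0$, the function $F^2/(e^\xi-1)$ is continuous on the closed disc. It vanishes at the centre, so its boundary values have mean zero. As $(e^{i\phi}-1)^{-1}=-(1+iT)/2$, we obtain
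\begin{equation}\label{identity}
\int_0^\pi\bigl(b^2+2Tab-a^2\bigr)\,d\phi=0.
\end{equation}

Put
$$
\kappa=\min\{q^2,1\},\qquad k=\kappa(2\cos\theta-1)T,\qquad M=\frac{1-\kappa}{q^3\cos\theta}+\frac{2\kappa}{q^3}.
$$
Then $b^2\ge2kab-\kappa^2T^2a^2$ and $2(k+T)ab=TM(Y^2)'$. The function $M$ is Lipschitz, and $TY^2$ vanishes at $0$ and at $\pi$. Inserting these relations into \eqref{identity} and integrating by parts, we find that
$$
\int_0^\pi Ra^2\,d\phi\le0,\qquad\text{where }R=\tfrac12(1+T^2)q^6M-Tq^6M'-1-\kappa^2T^2.
$$
Since $q'=q^{-2}\sin\theta>0$, it suffices to show that $R>0$ wherever $q\ne1$.

If $q>1$, then $M=2q^{-3}$ and
$$
R=(1+T^2)(q^3-1)+6T\sin\theta>0.
$$
If $q<1$, then $M=(q^{-2}-1)/U+2/q$. From $0<U\le q$ and $U'\ge0$ we get
$$
q^6M\ge q^3(1+q^2)\ge2q^4\qquad\text{and}\qquad-q^6M'\ge2(1+q^2)\sin\theta.
$$
Together with \eqref{lower}, this yields
$$
R\ge(1+q^2)\bigl(2T\sin\theta-1+q^2\bigr)\ge(1+q^2)(1-q)\Bigl(\frac2q-1-q\Bigr)>0.
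$$
Hence $a\equiv0$, and therefore $b\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nek}]
Since $q^{-3}\le\mu/3$, the last identity in \eqref{moments} shows that $\mu>3$ for every solution. Let $X$ be the space of odd $2\pi$-periodic $C^1$ functions, and let $\mathcal S\subset(3,\infty)\times X$ be the set of solutions. We write \eqref{nek} as $\theta=G(q^{-3}\sin\theta)$, with $q$ given by \eqref{LC}. The right hand side is analytic in $(\mu,\theta)$, and its derivative in $\theta$ is compact. By Proposition \ref{prop:nondeg}, the implicit function theorem applies at every point of $\mathcal S$. By \eqref{kernel}, $\theta/\sin\phi$ has a positive lower bound. So the inequalities in \eqref{nek} persist under small perturbations in $X$, and $\mathcal S$ is locally an analytic graph over the $\mu$-axis.

Let $(\mu_n,\theta_n)\in\mathcal S$ with $\mu_n\to\mu\in[3,\infty)$. The right hand sides in \eqref{nek} are bounded. So $\theta_n$ is bounded in $C^{1/2}$, and then in $C^{1,1/2}$. A subsequence converges in $X$ to a function $\theta$ which is nonnegative on $(0,\pi)$. Since $U\ge q_c$ by Lemma \ref{lem:apriori}, we have $\cos\theta\ge(1+\pi\mu)^{-1/3}$. If $\theta\not\equiv0$, the positivity of $G$ now shows that $(\mu,\theta)\in\mathcal S$. If $\theta\equiv0$, the last identity in \eqref{moments} forces $\mu=3$.

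The projection $\mathcal S\to(3,\infty)$ is therefore a covering map. So $\mathcal S$ is a disjoint union of analytic graphs over $(3,\infty)$, and there is at least one by \cite{KN}. On each graph, $\theta\to0$ as $\mu\searrow3$. Hence $q_c/q_t<1$ tends to $1$ on each graph. Two distinct graphs would thus contain two waves with the same ratio $q_c/q_t$. By means of the scaling $(x,y,\psi)\mapsto(\alpha x,\alpha y,\alpha^{3/2}\psi)$, we can make their crest speeds equal. The waves then coincide by Theorem \ref{th:main}(i), a contradiction. So there is exactly one graph.

By the same argument, $q_c/q_t$ is injective on this graph. It tends to $0$ as $\mu\to\infty$, because $q_c^3=3/\mu$ and $q_t\ge c\ge1$. The last assertion of the theorem now follows by scaling from Theorem \ref{th:main}(i), where the existence for $r=0$ is given by \cite{To1,AFT}.
\end{proof}

\section{Appendix: two extreme waves near the crest}

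It remains to prove the following fact, which was used in Lemma \ref{lem:wwadm}. The exponents in the proof were found by Grant \cite{Gr}. The use of the Mellin transform follows Amick and Fraenkel \cite{AF}, who expanded a single extreme wave at its crest.

\begin{proposition}\label{prop:corner}
Let $H_1,H_2$ be the Dubreil-Jacotin functions of two extreme waves, and suppose that $w=H_1-H_2\not\equiv0$. Then $w$ takes both signs in every neighbourhood of $(0,0)$, and $w(0,p)\ne0$ for small $p>0$.
\end{proposition}

\begin{proof}
We work in a small half disc $\{\re\xi\ge0,\ 0<|\xi|\le r\}$, and we use the following form of the Phragm\'en--Lindel\"of principle. Suppose that a function is continuous on this set, holomorphic in its interior and bounded by a power of $1/|\xi|$. If it has a finite limit as $\xi\to0$ along the imaginary axis, then it has this limit as $\xi\to0$ in the half disc.

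Let $Z_j,\zeta_j$, $j=1,2$, belong to the two waves, and let $\zeta_0=\frac13\log(3g\xi/2)$ be the Stokes corner flow. All three satisfy \eqref{LC} with $q_c=0$. Since $\theta_j\to\pi/6$ on the surface as $\phi\searrow0$, we have $\zeta_j-\zeta_0\to0$ along the imaginary axis. We apply the principle above to the bounded function $(1+e^{\zeta_j-\zeta_0})^{-1}$, and we conclude that $\zeta_j-\zeta_0\to0$ as $\xi\to0$.

\smallskip
\noindent\emph{Step 1: an equation for the Mellin transform.}
Let $F=\zeta_j-\zeta_k$, where $j,k\in\{0,1,2\}$. Write $F(i\phi)=a(\phi)+ib(\phi)$, and put $\omega=|\theta_j-\pi/6|+|\theta_k-\pi/6|$ on $(0,r)$. By \eqref{LC} and the mean value theorem,
\begin{equation}\label{hardy}
a(\phi)=\frac1{\sqrt3\,\phi}\int_0^\phi b+\mathcal Eb(\phi),\qquad\mathcal Eb(\phi)=\frac1\phi\int_0^\phi\varepsilon(\phi,t)b(t)\,dt,
\end{equation}
with $|\varepsilon(\phi,t)|\le C\bigl(\omega(t)+\phi^{-1}\int_0^\phi\omega\bigr)$.

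Let $L_\sigma$ be the space of functions on $(0,r)$ with $\|b\|_\sigma^2=\int_0^r|b|^2\phi^{-2\sigma-1}\,d\phi<\infty$, and put $\hat b(z)=\int_0^rb(\phi)\phi^{-z-1}\,d\phi$. By Hardy's inequality, the map $b\mapsto\phi^{-1}\int_0^\phi b$ has norm at most $(1+\sigma)^{-1}$ on $L_\sigma$ for $\sigma>-1$. For $\re z<0$, Cauchy's theorem for $F(\xi)\xi^{-z-1}$ gives
\begin{equation}\label{cauchy}
\cos\frac{\pi z}2\,\hat b(z)-\sin\frac{\pi z}2\,\hat a(z)=\frac{r^{-z}}2\int_{-\pi/2}^{\pi/2}F(re^{i\vartheta})e^{-iz\vartheta}\,d\vartheta.
\end{equation}
The right hand side is entire. After an integration by parts, it is bounded by $Cr^{-\re z}e^{\pi|\im z|/2}/|z|$, with $C$ independent of $z$. The transform of $\phi^{-1}\int_0^\phi b$ is $\bigl(\hat b(z)-r^{-1-z}\int_0^rb\bigr)/(1+z)$. Hence
\begin{equation}\label{mellin}
\chi(z)\hat b(z)=\sin\frac{\pi z}2\,\widehat{\mathcal Eb}(z)+B(z),\qquad\chi(z)=\cos\frac{\pi z}2-\frac{\sin(\pi z/2)}{\sqrt3\,(1+z)}.
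\end{equation}
Here $B$ is holomorphic for $\re z>-1$. As $|\im z|\to\infty$ in a vertical strip, $|\chi(z)|$ is comparable to $e^{\pi|\im z|/2}$ and $B/\chi=O(1/|z|)$.

With $\rho=1+z$, the zeros of $\chi$ satisfy $\sqrt3\rho\sin(\pi\rho/2)+\cos(\pi\rho/2)=0$. So $\rho^2$ is an eigenvalue of the self-adjoint problem
$$
-v''=\rho^2v\ \text{ in }(0,\pi/2),\qquad v'(0)=0,\qquad\sqrt3\,v'(\pi/2)=v(\pi/2).
$$
Thus the zeros with $\re z>-1$ are real. They are simple, because $\sqrt3\rho+\cot(\pi\rho/2)$ has derivative $\sqrt3-\frac\pi2(1+3\rho^2)$ at each of them, and inspection shows that there is none with $0<\rho\le3/2$. In particular, they all satisfy $z>1/2$.

\smallskip
\noindent\emph{Step 2: $b\in L_{1/2}$.}
Inverting \eqref{mellin} on the line $\re z=-1/2$, we obtain $b=\mathcal T\mathcal Eb+b_0$. Here $b_0\in L_{1/2}$, and $\mathcal T$ is the Mellin multiplier $\sin(\pi z/2)/\chi(z)$, followed by restriction to $(0,r)$. This multiplier is bounded and holomorphic for $|\re z|\le1/2$. So $\mathcal T$ is bounded on $L_{-1/2}$ and on $L_{1/2}\subset L_{-1/2}$, uniformly in $r$. For small $r$, the operator $\mathcal T\mathcal E$ is therefore a contraction on both spaces. Hence $b\in L_{1/2}$.

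Taking $k=0$, we see that $\theta_j-\pi/6\in L_{1/2}$, and so $\omega\in L_{1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{gain}
|\mathcal Eb(\phi)|\le C\phi^{\sigma+1/2}\qquad\text{whenever }b\in L_\sigma\text{ and }\sigma\ge0.
\end{equation}
From now on, let $F=\zeta_1-\zeta_2$ and $\beta=\sup\{\sigma:b\in L_\sigma\}\ge1/2$.

\smallskip
\noindent\emph{Step 3: $\beta<\infty$.}
Otherwise \eqref{cauchy} holds for all $z$. On the line $\re z=\sigma\in\frac12+\mathbb N$ we have $|\cos(\pi z/2)|=|\sin(\pi z/2)|\ge\frac12e^{\pi|\im z|/2}$. Plancherel's theorem and \eqref{hardy} then give
$$
\|b\|_\sigma\le\|a\|_\sigma+Cr^{-\sigma}\le\frac C{1+\sigma}\|b\|_\sigma+Cr^{-\sigma},
$$
with $C$ independent of $\sigma$. So $r^\sigma\|b\|_\sigma$ stays bounded as $\sigma\to\infty$, and $a=b=0$ on $(0,r)$. Then $F\equiv0$, and $w$ vanishes near $(0,0)$. By unique continuation, this contradicts $w\not\equiv0$.

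\smallskip
\noindent\emph{Step 4: the leading term.}
By \eqref{gain}, $\mathcal Eb\in L_\sigma$ for all $\sigma<\beta+1/2$. In the inversion of \eqref{mellin}, we may therefore move the line of integration from slightly left of $\beta$ to some $\sigma$ slightly right of $\beta$. Since $b\notin L_\sigma$, we must cross a pole. Thus $\chi(\beta)=0$, and $b$ is the sum of a nonzero real multiple of $\phi^\beta$ and an element of $L_\sigma$. By \eqref{hardy} and $\chi(\beta)=0$, there is a real $k_0\ne0$ with $F(i\phi)-k_0(i\phi)^\beta\in L_\sigma$.

We now integrate $Z_1'-Z_2'=-e^{-\zeta_0}F\,(1+o(1))$ along the imaginary axis, starting from $Z_j(0)=0$, and we apply the Phragm\'en--Lindel\"of principle. For a real $k_1\ne0$, this gives
$$
Z_1(\xi)-Z_2(\xi)=k_1\xi^{\beta+2/3}(1+o(1))\qquad\text{as }\xi\to0.
$$
Fix $\vartheta\in[0,\pi/2)$. Let $\xi=|\xi|e^{i\vartheta}$, $p=\re\xi$ and $Z_j(\xi)=y_j+ix_j$, so that $y_j=H_j(x_j,p)$. Along a streamline, $\partial_\phi x$ is comparable to $|\xi|^{-1/3}$, while $x_1-x_2=o(|\xi|^{2/3})$. Hence $\partial_xH_2(\cdot,p)=\tan(\vartheta/3)+o(1)$ between $x_1$ and $x_2$. Consequently,
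$$
w(x_1,p)=y_1-y_2-\Bigl(\tan\frac\vartheta3+o(1)\Bigr)(x_1-x_2)=k_1|\xi|^{\beta+2/3}\Bigl(\frac{\cos((1+\beta)\vartheta)}{\cos(\vartheta/3)}+o(1)\Bigr).
$$
The choice $\vartheta=0$ shows that $w(0,p)\ne0$ for small $p>0$. Since $\cos((1+\beta)\vartheta)$ changes sign in $[0,\pi/2)$, the function $w$ takes both signs in every neighbourhood of $(0,0)$.
\end{proof}

\end{document}
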